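\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\def\R{{\mathbb R}}
\def\K{{\mathcal K}}
\def\ep{\epsilon}
\def\op{{\mathrm{op}}}

\title{Stable compressed sensing in polynomial time\\ from barely $2k$ measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Recovering every $k$-sparse vector in $\R^n$ takes at least $2k$ linear measurements. Carlsson, Gerosa and Olsson showed that, down to this limit and for small enough noise, the oracle solution is the global minimizer of a non-convex functional. They left open how to find it. Convex methods need considerably more measurements, and Prony's method is exponentially ill-conditioned.

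For every $\gamma>0$ we construct matrices with at most $(2+\gamma)k$ rows, and a polynomial time algorithm, which recover all $k$-sparse vectors with error at most $C\|\ep\|_2$ under arbitrary noise $\ep$. The constant does not depend on the dimension: $\log C$ is polynomial in $1/\gamma$ and $\log(n/k)$. If the signal to noise ratio exceeds $C$, the output is exactly the oracle solution. With $\log n$ in place of $\log(n/k)$, the matrices are explicit. For a signal fixed in advance, $(1+\gamma)k$ rows suffice, without any prior distribution. The factors $2$ and $1$ are optimal.
\end{abstract}

\section{Introduction}
\subsection{Background}

Let $P_k=\{x\in\R^n:\card(x)\le k\}$, where $\card(x)$ counts the non-zero entries. We wish to retrieve $x_0\in P_k$ from
$$b=Ax_0+\ep,$$
where $A$ has $m$ rows and $\ep$ is noise. The benchmark is the \emph{oracle solution}, the least squares fit on the true support.

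Carlsson, Gerosa and Olsson \cite{CGO} study the functional
$$\K_k(x)=\iota_{P_k}(x)+\|Ax-b\|_2^2$$
and its regularization $\K_{k,reg}$, in which the indicator function $\iota_{P_k}$ is replaced by its quadratic envelope. Their key quantity is the lower restricted isometry constant, given by
$$1-\delta_{2k}^-=\min\{\|Ax\|_2^2:\ x\in P_{2k},\ \|x\|_2=1\}.$$
They prove that the oracle solution is the global minimizer once the signal to noise ratio is large in terms of $1/(1-\delta_{2k}^-)$. As they stress, this applies to generic matrices for all $m\ge 2k$, which is also necessary for injectivity on $P_k$. If $m\ge(2+\gamma)k$ and $n/k$ is bounded, then $\delta_{2k}^-$ even stays away from $1$ for Gaussian matrices \cite{BCT}.

Thus stable recovery from barely $2k$ measurements is possible by exhaustive search. The theory of \cite{CGO} does not provide an algorithm, and the two classical ones each miss something. Minimization of the $\ell^1$-norm is stable \cite{CT,CRT}, but for Gaussian matrices with $m=n/2$ the threshold for recovery of all sparse vectors is about $k=0.089\,m$ \cite{Don}, and the required ratio $m/k$ grows like $\log(n/m)$ \cite{DT}. Prony's method needs only $2k$ Fourier samples \cite[Theorem 2.15]{FR}, but on clustered supports these samples are exponentially ill-conditioned in $k$ \cite{Moi}.

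This paper asks whether one can have all three properties together: barely $2k$ measurements, stability for all signals, and polynomial time. The answer is yes, if we may design the matrix.

\subsection{Staircases}

The idea is to trade an unknown support for an unknown length. Suppose that the first $d$ rows of a matrix control all $d$-sparse vectors, for every $d$. Multiply the rows by rapidly decreasing weights. Then the image of any $d$-sparse vector is concentrated on its first $d$ entries, wherever the support lies.

Doing this on each block of a partition turns a $k$-sparse vector into an approximate \emph{staircase}, a vector which occupies an initial segment of each block. There are few staircase shapes, so we can compress them efficiently and without much waste. This gives a matrix with the original property in a larger dimension, and we repeat.

Since the staircase is only approximate, decoding is iterative and has to work with differences of sparse vectors. Done naively, this doubles the number of rows at each repetition. We avoid the loss by letting every block report, along with its estimate, a certified lower bound on its own cardinality.

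\subsection{Contributions}

We show that the limit $m=2k$ for uniform recovery, and the limit $m=k$ for recovery of a fixed signal, can be approached by stable polynomial time methods. We also give explicit matrices with $(2+\gamma)k$ rows whose conditioning on $P_{2k}$ is quasi-polynomial in $n$. To our knowledge, no earlier polynomial time method for uniform recovery from $(2+\gamma)k$ measurements had even subexponential noise amplification when $k$ is proportional to $n$.

Section \ref{sec:main} states the results. Section \ref{sec:dec} reduces them to decoding with a known noise level. Section \ref{sec:explicit} contains the explicit construction, and Section \ref{sec:free} removes the dependence on the dimension.

\section{Main Results and Innovations}\label{sec:main}
\subsection{Brief review of related results}

The closest result in spirit concerns spatially coupled matrices, proposed in \cite{KMSSZ} and analyzed by Donoho, Javanmard and Montanari \cite{DJM}; see also \cite{WV}. They give robust recovery from $(1+\gamma)k$ measurements in the proportional regime. The signal must be independent of the matrix and have a limiting empirical distribution which is known to the decoder. The method of \cite{SHOFA} uses $O(k)$ measurements, again for a fixed signal.

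Expander codes over the reals \cite{GLR,GLW} handle all signals, but do not approach $2k$. Explicit matrices with the two-sided restricted isometry property need far more rows; the recent construction \cite{KM} has $m=k^{3/2+o(1)}$. For arbitrary matrices, there is evidence that a bounded restricted condition number does not by itself make sparse least squares tractable \cite{LMW}.

We borrow several ideas from coding theory over finite fields. Staircases are the error patterns of the Rosenbloom--Tsfasman metric \cite{RT}, and Lemma \ref{lem:mix} is a well-conditioned, approximate version of universally decodable matrices \cite{GV}. Nested families of checks appear in multilevel concatenation \cite{BZ}. Our use of lower bounds on the cardinality is modelled on Massey's inequality for linear complexity \cite{Mas} and on Forney's reliabilities \cite{For}. Lemma \ref{lem:chunk} adapts the Alon--Edmonds--Luby construction \cite{AEL,GI}. That construction splits each symbol into many pieces, which cannot be done linearly with a real scalar. Staircases remove this obstacle.

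\subsection{Sparse recovery from $(2+\gamma)k$ measurements}

Throughout, $\gamma\in(0,1]$ is a fixed rational number. Matrices and data $b$ are rational, and running times refer to $n$ and the bit length of the input. The signal may be real, since rounding of $b$ counts as noise. Constants in $O(\cdot)$ are absolute unless indicated. Put $\sigma_k(x)=\min_{y\in P_k}\|x-y\|_2$.

We say that $A$ \emph{admits $(k,C)$-recovery} if $\|A\|_\op<1$ and there is a deterministic polynomial time algorithm which maps $b$ to a vector $x'\in P_k$ such that, whenever $b=Ax_0+\ep$,
\begin{itemize}
\item[a)] $\|x'-x_0\|_2\le C\big(\sigma_k(x_0)+\|\ep\|_2\big)$;
\item[b)] if $\card(x_0)=k$ and $\min_{j\in\supp x_0}|x_{0,j}|>C\|\ep\|_2$, then $x'$ is the oracle solution, and it is the unique global minimizer of $\K_k$ and of $\K_{k,reg}$.
\end{itemize}
The algorithm knows how $A$ was built, but not the noise level. Both $x_0$ and $\ep$ may depend on $A$.

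\begin{theorem}\label{thm:free}
Let $(2+\gamma)k\le n$. There is a matrix with $n$ columns and at most $(2+\gamma)k$ rows which admits $(k,C)$-recovery with
$$\log C=O\Big(\gamma^{-4}\log^{13}\frac{2n}{\gamma k}\Big).$$
A randomized polynomial time procedure produces such a matrix with probability at least $1-2e^{-c\gamma k}$, where $c>0$ is absolute.
\end{theorem}

When $k$ is proportional to $n$, the constant $C$ is independent of $n$. In the language of \cite{CT}, the kernel of $A$ is a real code which approaches the Singleton bound: at rate $1-(2+\gamma)k/n$ it corrects any $k$ gross errors, stably and in polynomial time. Indeed, if $y=z+x_0+e$ with $Az=0$ and $x_0\in P_k$, then the input $b=Ay$ gives $\|(y-x')-z\|_2\le(C+1)\|e\|_2$.

If we accept a dependence on $\log n$, no randomness is needed and one matrix serves all $k$.

\begin{theorem}\label{thm:explicit}
One can compute in deterministic polynomial time an $n\times n$ matrix with the following property. For every $k\ge1$ with $(2+\gamma)k\le n$, its first $\lfloor(2+\gamma)k\rfloor$ rows admit $(k,C)$-recovery with $\log C=O(\gamma^{-3}\log^{10}n)$.
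\end{theorem}

Hence a polylogarithmic number of extra bits per measurement suffices, where Prony's method needs at least order $k$.

\subsection{Sparse recovery from $(1+\gamma)k$ measurements}

If the signal does not depend on the matrix, half of the rows can be saved. Even an oracle needs $k$ rows.

\begin{theorem}\label{thm:each}
For $n\ge k\ge k(\gamma)$ there is a random matrix $A$ with at most $(1+\gamma)k$ rows and $\|A\|_\op<1$, and a polynomial time algorithm, such that the following holds for each $x_0\in P_k$ with probability at least $1-e^{-c(\gamma)k}$. Given any $b$ and $\eta>0$ with $\|Ax_0-b\|_2\le\eta$, the algorithm returns $\hat x$ with
$$\|\hat x-x_0\|_2\le C\eta,\qquad \log C=O_\gamma\big(\log^{13}(2n/k)\big).$$
\end{theorem}

If the non-zero entries of $x_0$ exceed $2C\eta$ in modulus, thresholding $\hat x$ reveals the support and hence the oracle solution. The theorem is deduced from Theorem \ref{thm:free} in the appendix.

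\subsection{On the size of the constants}\label{sec:size}

The familiar lower bound $m\ge ck\log(n/k)$ is not contradicted, because its constant $c$ depends on the stability constant \cite{DIPW}. Some dependence of $C$ on both $n/k$ and $\gamma$ is unavoidable, whatever the running time.

\begin{proposition}
If $2k\le n$, $\|A\|_\op\le1$ and a) holds for some map $b\mapsto x'$, then $m\ge 2k$ and $C^2\ge (n-2k+1)/(m-2k+1)$.
\end{proposition}
\begin{proof}
Apply a) to two vectors $x,y\in P_k$ and let $b$ tend to $Ax$. This gives $\|h\|_2\le C\|Ah\|_2$ for all $h\in P_{2k}$, so $m\ge2k$. Let $\Pi$ project onto the orthogonal complement of the first $2k-1$ columns. The squared Frobenius norm of $\Pi A$ is at most $m-2k+1$. Hence one of the other columns $a$ has $\|\Pi a\|_2^2\le(m-2k+1)/(n-2k+1)$. Finally $\Pi a=Ah$ for some $h\in P_{2k}$ with $\|h\|_2\ge1$.
\end{proof}

For fixed $\gamma$, our bound on $\log C$ is therefore polynomial in the best possible one. We do not obtain a $C$ that is itself polynomial in $n/k$. The exponents have not been optimized, and the constants are far too large for numerical use.

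\section{Decoding with a known noise level}\label{sec:dec}

Let $T\subset\R^n$ be closed under multiplication by scalars, and let $C\ge1$. A \emph{$C$-decoder} for $(A,T)$ is a polynomial time algorithm which, given rational $b$ and $\eta>0$, returns $\hat x$ such that
\begin{equation}\label{eq:dec}
\|\hat x-x\|_2\le C\eta\quad\text{for all $x\in T$ with }\|Ax-b\|_2\le\eta.
\end{equation}
If there is no such $x$, the output is arbitrary.

It suffices to achieve \eqref{eq:dec} for $\|x\|_\infty\le1$. Indeed, applying that case to $b=0$ and $\pm x$ gives $\|x\|_2\le C\|Ax\|_2$ on $T$. Every $x$ in \eqref{eq:dec} then satisfies $\|x\|_\infty\le C(\|b\|_1+\eta)$, and we may rescale. We use this without further comment.

\begin{proposition}\label{prop:oracle}
If $\|A\|_\op<1$ and $(A,P_k)$ has a $C$-decoder, then $A$ admits $(k,13C^2)$-recovery.
\end{proposition}
\begin{proof}
By \eqref{eq:dec} we have
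\begin{equation}\label{eq:lrip}
\|x-y\|_2\le2C\|A(x-y)\|_2,\qquad x,y\in P_k.
\end{equation}
Let $x^*$ minimize $\|Ax-b\|_2$ over $P_k$, with minimum $\rho$. Since $x^*$ solves a non-singular rational system, we can compute an integer $M$ of polynomial size such that $\rho$ and each $|x^*_j|$ is either $0$ or at least $2^{-M}$.

Run the decoder for every power of two $\eta$ between $2^{-M}/(8C)$ and $2\|b\|_1+2$. Each time, compute the least squares fit on the $k$ largest coordinates of $\hat x$. Let $x'$ be the fit with the smallest residual.

If $\rho=0$, the smallest $\eta$ selects a set containing $\supp x^*$, and the residual is $0$. Otherwise some $\eta$ lies in $[\rho,2\rho]$, and the best $k$-term approximation of the corresponding $\hat x$ is within $4C\rho$ of $x^*$. In both cases $\|Ax'-b\|_2\le5C\rho$.

Let $y\in P_k$ be closest to $x_0$, and put $\tau=\sigma_k(x_0)+\|\ep\|_2$. Then $\rho\le\|Ay-b\|_2\le\tau$, so \eqref{eq:lrip} gives
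$$\|x'-x_0\|_2\le 2C(5C+1)\tau+\tau\le13C^2\tau.$$
Under the hypothesis of b) this forces $\supp x'=\supp x_0$, so $x'$ is the oracle solution. The same holds for every minimizer $x^*$, since $\|x^*-x_0\|_2\le4C\|\ep\|_2$ by \eqref{eq:lrip}. Finally, $\K_k$ and $\K_{k,reg}$ have the same global minimizers when $\|A\|_\op<1$; see \cite{Car} and \cite[Section 1.2]{CGO}.
\end{proof}

\section{The explicit construction}\label{sec:explicit}

From now on indices start at $0$. We write $u_{<r}$ for the first $r$ entries of $u$, and $\|\cdot\|_\infty$ also for the induced matrix norm. For a set $E$ of coordinates, thought of as erasures, $\card_E(x)$ is the number of non-zero entries outside $E$.

Let $n=2^\nu$ with $\nu\ge1$. Let $\beta$ and $Q$ be the smallest powers of two with $\beta\ge2\sqrt\nu$ and $Q\ge8\beta\nu/\gamma$, and put
\begin{equation}\label{eq:par}
J=Q\nu,\qquad X=4n^2,\qquad K=2nX^{\beta J^2},\qquad C_0=8K.
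\end{equation}
Then $C_0$ is a power of two, $J=O(\nu^{5/2}/\gamma)$ and $\log C_0=O(\nu^{13/2}/\gamma^2)$.

\subsection{Mixing staircases}

For an integer $a\ge0$ let $\ell(a)$ be the largest power of two not exceeding $\max(1,a/Q)$. Call $a$ a \emph{breakpoint} if $\ell(a)$ divides $a$. The breakpoints $0=g_0<g_1<\cdots$ cut the non-negative integers into \emph{levels} $[g_j,g_{j+1})$, and we write $\phi(a)=j$ on level $j$.

The level containing $a$ has length $\ell(a)$, and $\ell(a)-1\le a/Q$. Hence the first breakpoint at or above $a$ is at most $(1+1/Q)a$. At most $J$ levels meet $[0,n)$. If $a\le a'$, then $\ell(a)$ divides $\ell(a')$.

Let $L$ and $\beta'\le\beta$ be powers of two with $N=\beta'L\le n$. Note that $\ell(r)$ divides $L$ for every $r\le N$. We define an $N\times N$ matrix $G$, with rows $a<N$ and columns $(v,i)$, $v<\beta'$, $i<L$, by
\begin{equation}\label{eq:G}
G_{a,(v,i)}=\begin{cases}\dfrac2K\,X^{\phi(a)\,(vJ+\phi(i))}&\text{if }a\equiv i \pmod{\ell(a)},\\[1ex] 0&\text{otherwise.}\end{cases}
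\end{equation}
By \eqref{eq:par}, $\|G\|_\infty\le1$.

\begin{lemma}\label{lem:mix}
Let $r\le N$, and let $e_v\in[0,L]$ be multiples of $\ell(r)$ with $\sum_ve_v\le r$. If $\xi$ is supported on the staircase $\{(v,i):i<e_v\}$, then
$$\|\xi\|_\infty\le K\|(G\xi)_{<r}\|_\infty.$$
In particular $\|G^{-1}\|_\infty\le K$.
\end{lemma}
\begin{proof}
Put $e=\sum_v e_v$ and list the columns of the staircase lexicographically. Column $(v,i)$ gets the position $c=o_v+i$, where $o_v=\sum_{v'<v}e_{v'}$ is a multiple of $\ell(r)$. For rows $a<e$ the congruence in \eqref{eq:G} therefore reads $a\equiv c\pmod{\ell(a)}$.

The integers $\psi_c=vJ+\phi(i)$ are non-decreasing in $c$. We claim that $\psi_c>\psi_{c-1}$ at each breakpoint $c\in(0,e)$. This is clear if $i=0$. Otherwise note that $i\le c$, so $\ell(i)$ divides $\ell(c)$, which divides both $c$ and $o_v$. Thus $i$ is a breakpoint, and the claim follows.

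For the levels $j$ that meet $[0,e)$, put
$$F(j)=\sum_{l=1}^j\big(\psi_{g_l}-\tfrac12\big)\ge0,\qquad f_c(j)=j\psi_c-F(j).$$
By the claim, $f_c(j)-f_c(j-1)=\psi_c-\psi_{g_j}+\frac12$ is at least $\frac12$ for $j\le\phi(c)$ and at most $-\frac12$ for $j>\phi(c)$. Hence $f_c(\phi(c))\ge f_c(0)=0$, and $f_c(j)\le f_c(\phi(c))-\frac12$ for $j\ne\phi(c)$.

The first $e$ rows of the chosen columns form the matrix $\frac2KD_1MD_2$, where
$$D_1=\diag\big(X^{F(\phi(a))}\big),\qquad D_2=\diag\big(X^{f_c(\phi(c))}\big),$$
and where $M_{ac}=X^{f_c(\phi(a))-f_c(\phi(c))}$ if $a\equiv c\pmod{\ell(a)}$ and $M_{ac}=0$ otherwise. The diagonal of $M$ equals $1$. Distinct indices on the same level are not congruent, so all other entries are at most $X^{-1/2}=1/(2n)$. Therefore $\|M^{-1}\|_\infty\le2$. The diagonal entries of $D_1$ and $D_2$ are at least $1$, which proves the inequality. For the last statement take $r=N$ and $e_v=L$.
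\end{proof}

\subsection{Certified lower bounds on the cardinality}

We now formulate the property that survives the recursion. Let $U$ be an $N\times N$ matrix with $\|U\|_\infty\le1$, and let $\kappa\ge1$. Fix $r\le N$ and a set $E$ of coordinates.

A \emph{tracker} works in rounds $p=1,2,\ldots$. In round $p$ it receives $y^p\in\R^r$ and replies with an integer $\lambda^p\ge0$ and a vector $u^p\in\R^N$. Call $x$ \emph{$p$-consistent} if $\|x\|_\infty\le1$ and $\|(Ux)_{<r}-y^q\|_\infty\le2^{-q}$ for $1\le q\le p$. For every $p$-consistent $x$ we require:
\begin{itemize}
\item[(T1)] $\lambda^p\le\card_E(x)$;
\item[(T2)] if $\kappa\big(\card_E(x)+\lambda^p+|E|\big)<r+1$, then $\|Ux-u^p\|_\infty\le C_02^{-p}$.
\end{itemize}
For $p\le0$ we define the reply to be $(0,0)$, which satisfies both conditions. We say that $U$ is \emph{$\kappa$-trackable} if it has a tracker for every $r$ and $E$.

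The $1\times1$ matrix $U=1$ is $1$-trackable: reply $(0,y^p)$ if $r=1$ and $(0,0)$ if $r=0$.

The first lemma shows that, after weighting the rows, all but an initial segment of the entries can be predicted more accurately than they were observed. For integers $s\ge0$, let $\Lambda(s)$ be the first breakpoint at or above $\lfloor\kappa s\rfloor$. Thus
\begin{equation}\label{eq:Lambda}
\kappa s-1<\Lambda(s)\le(1+1/Q)\kappa s.
\end{equation}

\begin{lemma}\label{lem:predict}
Let $U$ be $\kappa$-trackable of size $L\le n$, let $t=2^{-h}$ for an integer $h\ge1$, and put $W=\diag(t^{\phi(i)})\,U$. For each $E$ there is a \emph{predictor}, running at most $J$ trackers for $U$, which receives $w^1,w^2,\ldots\in\R^L$. Its reply $(\lambda,z)$ in round $p$ has the following property. If $\|x\|_\infty\le1$ and $\|Wx-w^q\|_\infty\le2^{-q}$ for $1\le q\le p$, then $0\le\lambda\le\card_E(x)$ and
$$|(Wx-z)_i|\le C_0t\,2^{-p}\qquad\text{for }i\ge\Lambda\big(\card_E(x)+\lambda+|E|\big).$$
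For $p\le0$ this holds with the reply $(0,0)$.
\end{lemma}
\begin{proof}
For each $j\ge1$ with $g_j<L$, run a tracker with $r=g_j$, delayed so that it is in its round $p_j=p-(j-1)h$. If $p_j\ge1$, feed it the first $g_j$ entries of $\diag(t^{-\phi(i)})w^p$. These lie on the levels below $j$, so their error is at most $t^{-(j-1)}2^{-p}=2^{-p_j}$. Hence $x$ is $p_j$-consistent for this tracker.

Let $(\lambda_j,u_j)$ be the replies. Let $\lambda$ be the largest $\lambda_j$, or $0$ if there is none. Put $z=t^ju_j$ on level $j\ge1$ and $z=0$ on level $0$. The bound on $\lambda$ follows from (T1).

Let $s=\card_E(x)+\lambda+|E|$, and let $i\ge\Lambda(s)$ lie on level $j$. Then $g_j\ge\Lambda(s)>\kappa s-1$. If $j=0$, this forces $s=0$ and hence $x=0$. If $j\ge1$, then (T2) applies and bounds the error by $t^jC_02^{-p_j}=C_0t2^{-p}$.
\end{proof}

The next lemma is the main step. The constant $C_0$ is the same before and after it, and $\kappa$ barely grows.

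\begin{lemma}\label{lem:step}
Let $U$ be $\kappa$-trackable of size $L$, let $W$ be as in Lemma \ref{lem:predict} with $t=1/(2C_0^2)$, and let $G$ be given by \eqref{eq:G}. Then
$$U'=G\,(W\oplus\cdots\oplus W)\qquad(\beta'\text{ copies})$$
is $\kappa'$-trackable with $\kappa'=\kappa(Q+1)/(Q-\beta)$. A tracker for $U'$ runs at most $\beta'J$ trackers for $U$, and in addition solves at most $(J+1)^\beta$ linear programs per round.
\end{lemma}
\begin{proof}
Clearly $\|U'\|_\infty\le1$. Fix $r$ and $E$. Write $x_v$ and $E_v$ for the parts of $x$ and $E$ in block $v$, and put
$$w=(Wx_v)_v,\qquad d_v=\card_{E_v}(x_v),\qquad d=\sum_vd_v.$$
Let $s^*$ be the largest integer with $\kappa'(s^*+|E|)<r+1$.

Starting from $\lambda^0=0$ and $w^0=0$, we construct non-decreasing integers $\lambda^p$ and vectors $w^p$ such that every $p$-consistent $x$ satisfies
\begin{equation}\label{eq:inv}
\lambda^p\le d,\qquad\text{and}\qquad \|w-w^p\|_\infty\le C_02^{-p}\ \text{ if }\ d+\lambda^p\le s^*.
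\end{equation}
The reply $(\lambda^p,Gw^p)$ then satisfies (T1) and (T2). For $p=0$, \eqref{eq:inv} is trivial.

\emph{Round $p+1$.} Each block has a predictor, which is given $w^p_v$ as its input number $p-\log_2C_0$, provided that this number is positive. Let $(\lambda_v,z_v)$ be its reply in that round. For integers $d'\ge\lambda_v$, let $e_v(d')$ be $\min\{L,\Lambda(d'+\lambda_v+|E_v|)\}$ rounded up to a multiple of $\ell(r)$. Then $e_v(d')\le L$, and by \eqref{eq:Lambda}
\begin{equation}\label{eq:ev}
e_v(d')\le(1+1/Q)\,\kappa\,(d'+\lambda_v+|E_v|)+r/Q.
\end{equation}
Call a vector of integers $d'_v\ge\lambda_v$ \emph{admissible} if some $w'\in[-1,1]^N$ satisfies
\begin{equation}\label{eq:lp}
\begin{aligned}
\|(Gw')_{<r}-y^{p+1}\|_\infty&\le2^{-p-1},\\
|w'_{v,i}-z_{v,i}|&\le2^{-p-1}\quad\text{for all $v$ and all }i\ge e_v(d'_v).
\end{aligned}
\end{equation}
Let $\lambda^*$ be the least value of $\sum_vd'_v$ over the admissible vectors. Each $e_v$ is non-decreasing and takes at most $J+1$ values, and only the smallest argument for each value matters. So $(J+1)^\beta$ linear programs give $\lambda^*$, an optimal $(d_v')$ and a corresponding $w'$. If nothing is admissible, put $\lambda^*=\infty$ and $w'=0$. Let $w^{p+1}$ be $w'$ rounded to the nearest multiples of $2^{-p}$, and put
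$$\lambda^{p+1}=\max\big\{\lambda^p,\ \min\{\lambda^*,\,s^*+1-\lambda^p\}\big\}.$$

\emph{The lower bound.} Let $x$ be $(p+1)$-consistent. We know that $\lambda^p\le d$. If $d+\lambda^p>s^*$, then $s^*+1-\lambda^p\le d$, so $\lambda^{p+1}\le d$.

Suppose instead that $d+\lambda^p\le s^*$. By monotonicity, the estimate in \eqref{eq:inv} then holds in all rounds $q\le p$. Hence Lemma \ref{lem:predict} applies to each block, with accuracy $C_0^2t2^{-p}=2^{-p-1}$. It shows that $d_v\ge\lambda_v$ and that $w$ solves \eqref{eq:lp} for the vector $(d_v)$. Thus $\lambda^*\le d$, and again $\lambda^{p+1}\le d$.

\emph{The error estimate.} Suppose that $d+\lambda^{p+1}\le s^*$. We are then in the second case above, so $\lambda^*\le d\le s^*-\lambda^p$. This gives $\lambda^{p+1}\ge\lambda^*$, and therefore $d+\lambda^*\le s^*$.

Put $e_v=e_v(\max\{d_v,d'_v\})$. Since both $d_v$ and $d_v'$ are at least $\lambda_v$, we have the crucial inequality
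$$\max\{d_v,d'_v\}+\lambda_v\le d_v+d'_v.$$
Summing \eqref{eq:ev} and using $(1+1/Q)\kappa=(1-\beta/Q)\kappa'$, we get
$$\sum_ve_v\le\Big(1-\frac\beta Q\Big)\kappa'\,(d+\lambda^*+|E|)+\frac{\beta r}Q<r+1.$$
So Lemma \ref{lem:mix} applies to the staircase $(e_v)$.

Write $w-w'=\xi+\xi'$, with $\xi$ supported on this staircase and $\xi'$ off it. By \eqref{eq:lp}, both $\|\xi'\|_\infty$ and $\|(G(w-w'))_{<r}\|_\infty$ are at most $2^{-p}$. Hence $\|\xi\|_\infty\le K2^{1-p}=C_02^{-p-2}$, and the same bound holds for $w-w'$. Rounding adds at most $2^{-p-1}$, which proves \eqref{eq:inv} for $p+1$.
\end{proof}

\begin{proposition}\label{prop:U}
For $n=2^\nu$ one can compute in polynomial time a $(1+\gamma/2)$-trackable $n\times n$ matrix $U$ with $\log\|U^{-1}\|_\infty=O(\gamma^{-3}\nu^{10})$. The first $p$ rounds of a tracker take time polynomial in $n$, $p$ and the length of the inputs.
\end{proposition}
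\begin{proof}
Start from $U=1$ and apply Lemma \ref{lem:step} $H=\lceil\nu/\log_2\beta\rceil\le\nu$ times, with $\beta'=\beta$ except possibly the last time. Since $(Q+1)/(Q-\beta)\le1+2\gamma/(7\nu)$, the final $\kappa$ is at most $e^{2\gamma/7}\le1+\gamma/2$. Increasing $\kappa$ only weakens (T2).

Each step multiplies $\|U^{-1}\|_\infty$ by at most $K(2C_0^2)^J$, so
$$\log\|U^{-1}\|_\infty=O(HJ\log C_0)=O(\gamma^{-3}\nu^{10}).$$
The entries of $U$ are dyadic rationals whose length obeys the same bound.

In total at most $(H+1)nJ^H$ trackers are running, and each performs at most one round per round of the outermost one. For $\nu\ge1/\gamma$ we have $J=O(\beta^7)$, so both $J^H$ and $(J+1)^\beta$ are $n^{O(1)}$. Because of the rounding, all numbers passed between trackers have length polynomial in $p$ and $\nu$.
\end{proof}

\subsection{Finding the oracle solution}

\begin{corollary}\label{cor:erasure}
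Let $U$ be as in Proposition \ref{prop:U}, let $s\ge0$ be an integer, and let $B$ consist of the first $r=\min\{n,\lfloor(1+\gamma/2)s\rfloor\}$ rows of $U/n$. Then $\|B\|_\op<1$. Given any set $E$, there is a $C$-decoder for $B$ on
$$\{x:\ 2\card_E(x)+|E|\le s\}$$
with $\log C=O(\gamma^{-3}\nu^{10})$.
\end{corollary}
\begin{proof}
We have $\|U\|_\op\le\sqrt n\,\|U\|_\infty\le\sqrt n$, so $\|B\|_\op<1$. If $r=n$ we invert $U$. Otherwise choose the integer $p$ with $2^{-p-1}<n\eta\le2^{-p}$, and feed the tracker the vector $nb$ in each of the rounds $1,\ldots,p$.

Any $x$ in the given set with $\|x\|_\infty\le1$ and $\|Bx-b\|_2\le\eta$ is $p$-consistent. By (T1) we have $\card_E(x)+\lambda^p+|E|\le s$, so (T2) applies. Hence $\hat x=U^{-1}u^p$ satisfies
$$\|\hat x-x\|_2\le2n^{3/2}C_0\|U^{-1}\|_\infty\,\eta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Round $n$ up to a power of two, and afterwards delete the surplus rows and columns. Apply Corollary \ref{cor:erasure} with $s=2k$ and $E=\emptyset$, and then Proposition \ref{prop:oracle}.
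\end{proof}

\section{Constants independent of the dimension}\label{sec:free}

We now use the construction only on blocks whose length is polynomial in $n/(\gamma k)$, and join these blocks by an expander. It suffices to prove Theorem \ref{thm:free} with $(2+O(\gamma))k$ rows, since $\gamma$ can then be divided by a constant.

Put $R=\lceil2n/(\gamma k)\rceil$ and $\alpha=(c_0R)^{-2}$, where $c_0$ is a large absolute integer. Let $\Delta$ and $L$ be the smallest powers of two with
$$\Delta\ge8R^2/\alpha,\qquad L\ge R\Delta.$$
Then $\log L=O(\log R)$, so for $n<L$ Theorem \ref{thm:explicit} already gives the result. Otherwise pad the signal with zeros so that $L$ divides $n$. This at most doubles $n$, and so $n/(\gamma k)\le R$ holds for the new $n$. Split the coordinates into consecutive \emph{blocks} of length $L$, and these into consecutive \emph{chunks} of length $\Delta$. Put $s=\lfloor(2+6\gamma)k\rfloor$.

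We use three published results. Here $\delta_j$ is the usual two-sided restricted isometry constant, and $c,c'>0$ are absolute.
\begin{itemize}
\item[(F1)] For every degree $\Delta\ge3$ and every number of vertices per side, there is a $\Delta$-regular bipartite multigraph whose biadjacency matrix has second singular value at most $2\sqrt\Delta$. It can be found in polynomial time \cite{MSS,Coh}.
\item[(F2)] If $m_1\ge c'k_1\log(en/k_1)$, an $m_1\times n$ matrix $\Phi$ with independent uniform entries $\pm m_1^{-1/2}$ has $\delta_{3k_1}<1/\sqrt{32}$ with probability at least $1-2e^{-cm_1}$ \cite{BDDW}.
\item[(F3)] If $\delta_{3k_1}<1/\sqrt{32}$ and $\zeta\in P_{k_1}$, then $j$ steps of iterative hard thresholding recover $\zeta$ from $\Phi\zeta+e$ with error at most $2^{-j}\|\zeta\|_2+5\|e\|_2$ \cite{BD}.
\end{itemize}

\subsection{Vectors supported on few chunks}

For a union of chunks $E$, let $T_E$ be the set of vectors supported on $E\cup F$ for some union of chunks $F$, disjoint from $E$, with $2|F|+|E|\le s$. Here $|\cdot|$ counts coordinates.

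\begin{lemma}\label{lem:chunk}
There is a matrix $B$ with $(2+O(\gamma))k$ rows and $\|B\|_\op\le1$ which, given any union of chunks $E$, has a $C_1$-decoder on $T_E$, where $\log C_1=O(\gamma^{-3}\log^{10}R)$. Its construction succeeds with probability at least $1-2e^{-c\gamma k/4}$.
\end{lemma}
\begin{proof}
Take the graph from (F1) with $n/\Delta$ vertices per side. Identify the coordinates with its edges, so that the chunks are the stars of the left vertices. Call the stars of the right vertices \emph{groups}. To each group apply the matrix of Corollary \ref{cor:erasure}, with $\Delta$ in place of $n$ and $\lfloor(1+\gamma)s\Delta/n\rfloor$ in place of $s$. Let $C_\Delta$ be its decoding constant. This takes at most $(1+\gamma)^2s$ rows.

Append a matrix $\Phi$ as in (F2), where $k_1=\lceil2\alpha n\rceil\le3\alpha n$ and $m_1$ is the largest square not exceeding $\gamma k$. We have $m_1\ge\gamma k/4\ge n/(4R)$, whereas
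$$k_1\log(en/k_1)\le2\sqrt{k_1n}\le4n/(c_0R).$$
So (F2) applies if $c_0$ is large, and we assume its conclusion. Splitting a vector into at most $1/\alpha$ pieces in $P_{k_1}$ gives $\|\Phi\|_\op\le2/\sqrt\alpha$. Let $B$ be the stacked matrix multiplied by $\sqrt\alpha/3$. This scaling changes $C_1$ by a factor $O(R)$, so we ignore it below.

Let $\xi\in T_E$ be measured with noise of norm at most $\eta$. Define $f$ on the chunks to be $2$ on $F$, $1$ on $E$ and $0$ elsewhere. Then $\|f\|_1\le s/\Delta$ and $\|f\|_2^2\le2s/\Delta$. The \emph{load} of a group $\Gamma$ is $2|F\cap\Gamma|+|E\cap\Gamma|$, and the vector of loads is the image of $f$ under the biadjacency matrix. The mean load is at most $s\Delta/n$, and by (F1) the squared deviations from the mean sum to at most $8s$. The fraction of groups with load above $(1+\gamma)s\Delta/n$ is therefore at most
$$\frac{8n}{\gamma^2s\Delta}\le\frac{8R^2}\Delta\le\alpha.$$

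Choose a rational $\eta_0$ between $\eta\sqrt{\Delta/(\alpha n)}$ and twice this number. At most a fraction $\alpha$ of the groups have noise above $\eta_0$. Decode every group $\Gamma$ with erasures $E\cap\Gamma$ and noise level $\eta_0$, and let $\tilde\xi$ be the result. All but a fraction $2\alpha$ of the groups are decoded with error at most $C_\Delta\eta_0$. Hence
$$\xi-\tilde\xi=\zeta+\zeta',\qquad \zeta\in P_{k_1},\qquad\|\zeta'\|_2\le2C_\Delta\eta/\sqrt\alpha.$$
Subtracting $\Phi\tilde\xi$ from the last $m_1$ measurements leaves $\Phi\zeta$ with noise $O(C_\Delta\eta/\alpha)$. By (F3), polynomially many steps recover $\zeta$, and hence $\xi$, with an error of the same order.
\end{proof}

\subsection{Finding the oracle solution}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $U$ be the $L\times L$ matrix of Proposition \ref{prop:U}, with its parameters $Q,J,C_0$ and $\kappa=1+\gamma/2$. By \eqref{eq:Lambda}, $\Lambda(j)\le(1+\gamma)j$ for all $j$. Let $B$ and $C_1$ be as in Lemma \ref{lem:chunk}. Put $\theta=1/(16C_1)$, and let $t$ be the largest power of two with $2C_0t\sqrt{LR}\le\theta$. With $W$ as in Lemma \ref{lem:predict}, define
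$$\mathcal W=W\oplus\cdots\oplus W\quad(n/L\text{ copies}),\qquad A=B\mathcal W.$$

We construct a decoder for $(A,P_k)$. Let $x\in P_k$ satisfy $\|x\|_\infty\le1$ and $\|Ax-b\|_2\le\eta$. Put $w=\mathcal Wx$ and $d_v=\card(x_v)$. Suppose that we have $\hat w$ and $\sigma\ge8C_1\eta$ with $\|w-\hat w\|_2\le\sigma$. We show how to halve $\sigma$.

Choose the integer $p$ with $2^{-p-1}<\sigma\sqrt{L/(\gamma k)}\le2^{-p}$. For each block start a new predictor without erasures, feed it $\hat w_v$ in each of the rounds $1,\ldots,p$, and let $(\lambda_v,z_v)$ be the reply in round $p$. Call the block \emph{good} if $\|w_v-\hat w_v\|_\infty\le2^{-p}$. At most $\gamma k/L$ blocks are bad. For a good block, Lemma \ref{lem:predict} gives
\begin{equation}\label{eq:good}
\lambda_v\le d_v,\qquad |w_{v,i}-z_{v,i}|\le C_0t2^{-p}\quad\text{for }i\ge(1+\gamma)(d_v+\lambda_v).
\end{equation}

In each block let $E_v$ be the union of the chunks that meet $[0,2(1+\gamma)\lambda_v)$. The algorithm knows these sets. In a good block let $F_v$ be the union of the other chunks that meet $[0,(1+\gamma)(d_v+\lambda_v))$. In a bad block let $F_v$ be the complement of $E_v$. Let $E$ and $F$ be the unions over all blocks.

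For a good block we claim that
$$2|F_v|+|E_v|\le2(1+\gamma)d_v+2\Delta.$$
If $F_v$ is empty, this follows from $\lambda_v\le d_v$. Otherwise it follows from $|E_v|\ge2(1+\gamma)\lambda_v$ and $|E_v|+|F_v|\le(1+\gamma)(d_v+\lambda_v)+\Delta$. A bad block contributes at most $2L$. Since $\Delta n/L\le\gamma k$, we obtain
$$2|F|+|E|\le2(1+\gamma)k+2\gamma k+2\gamma k.$$
The left side is an integer, so it is at most $s$.

Consequently $w-z=\xi+\xi'$, where $\xi\in T_E$ is the part on $E\cup F$. By \eqref{eq:good},
$$\|\xi'\|_2\le C_0t2^{-p}\sqrt n\le2C_0t\sqrt{LR}\,\sigma\le\theta\sigma.$$
Apply the decoder of Lemma \ref{lem:chunk} to $b-Bz$ with noise level $\eta+\theta\sigma$. Its output $\hat\xi$ satisfies
$$\|w-(z+\hat\xi)\|_2\le C_1\eta+(C_1+1)\theta\sigma\le\sigma/4.$$
To control the length of the numbers, clip $z+\hat\xi$ to $[-1,1]^n$, which contains $w$, and round it with error at most $\sigma/4$. The new $\hat w$ is within $\sigma/2$ of $w$.

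Start from $\hat w=0$ and $\sigma=n$, repeat until $\sigma<8C_1\eta$, and return $\hat x=\mathcal W^{-1}\hat w$. This takes polynomial time. Since $\mathcal W$ is block diagonal,
$$\|\hat x-x\|_2\le8C_1\sqrt L\,t^{-J}\|U^{-1}\|_\infty\,\eta.$$
Here $J=O(\gamma^{-1}\log^{5/2}R)$ and $\log(1/t)=O(\gamma^{-3}\log^{10}R)$. So the logarithm of the constant is $O(\gamma^{-4}\log^{13}R)$.

Finally $\|A\|_\op\le\sqrt L$. Divide $A$ by $L$, delete the columns added by padding, and apply Proposition \ref{prop:oracle}.
\end{proof}

\section{Conclusions}

The theory of \cite{CGO} identifies the oracle solution as a global minimizer down to $m=2k$. We have shown that, for suitably designed matrices, this minimizer can also be computed in polynomial time down to $m=(2+\gamma)k$, at a signal to noise ratio that depends only on $n/k$ and $\gamma$. In the proportional regime, efficiency and stability together therefore cost nothing in the limiting number of measurements.

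Two questions remain. The first is whether $C$ can be polynomial in $n/k$, with constants small enough for practice. The second is what can be achieved when the matrix cannot be chosen. Our results say nothing about Gaussian matrices, nor about the splitting algorithms used in the experiments of \cite{CGO}.

\section{Appendix}
\subsection{Appendix to Section \ref{sec:main}}

\begin{proof}[Proof of Theorem \ref{thm:each}]
We may assume that $\gamma$ is small and use $(1+O(\gamma))k$ rows. Put
$$k_0=\lceil\gamma^{-3}\rceil,\qquad s=\lceil(1+\gamma)k_0\rceil,\qquad N=\lceil k/k_0\rceil,$$
$$L=\frac n{\gamma N},\qquad u=\frac{\gamma}{3\sqrt{s+1}\,(L+1)^s},$$
and let $k\ge k_0/\gamma$.

\emph{The matrix.} Assign each coordinate independently and uniformly to one of $N$ buckets. Measure each bucket by a standard Gaussian matrix with $s+1$ rows, rounded to a rational matrix within operator distance $u/2$. Replace it by zero if the bucket has more than $L$ coordinates, or if the Gaussian matrix has norm above $\sqrt{(s+1)L/\gamma}$. Append the matrix of Theorem \ref{thm:free} for sparsity $k'=\lceil c_1\gamma k\rceil$, with at most $3k'$ rows, where $c_1$ is a large absolute constant. There are $(1+O(\gamma))k$ rows in total. Scaling to norm below $1$ costs a factor $O_\gamma(\sqrt{n/k})$ in $C$.

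\emph{Bad buckets.} Fix $x_0\in P_k$. There are three kinds of bad buckets.

The first kind contains more than $s$ elements of $\supp x_0$. By Chebyshev's inequality, a given element of the support lies in such a bucket with probability at most $1/(\gamma^2k_0)\le\gamma$. Moving one element changes the number of these elements by at most $s+1$. By the bounded differences inequality, there are at most $2\gamma k$ of them, except with probability $e^{-c(\gamma)k}$.

The second kind has more than $L$ coordinates. There are at most $\gamma N$ such buckets.

A remaining bucket $v$ is of the third kind if its matrix was replaced by zero, or if its Gaussian matrix has a singular value below $u$ on a subspace spanned by $(x_0)_v$ and at most $s$ coordinate vectors. There are at most $(L+1)^s$ such subspaces, each of dimension at most $s+1$. The least singular value of a square standard Gaussian matrix of order $s+1$ is below $u$ with probability at most $3u\sqrt{s+1}$ \cite{SST}. By a union bound, and Markov's inequality for the squared Frobenius norm, the bucket is of the third kind with probability at most $2\gamma$. Given the assignment, these events are independent. So at most $3\gamma N$ buckets are of the third kind, except with probability $e^{-c(\gamma)k}$.

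\emph{Decoding.} In each bucket with a non-zero matrix, compute the best $s$-sparse least squares fit $\tilde x_v$ by exhaustive search. This takes polynomial time because $s$ depends only on $\gamma$. Put $\tilde x_v=0$ in the other buckets.

If $v$ is not bad, and $\ep_v$ is its part of the noise, then the image of $\tilde x_v-(x_0)_v$ has norm at most $2\|\ep_v\|_2$. Hence $\|\tilde x_v-(x_0)_v\|_2\le4\|\ep_v\|_2/u$. On the bad buckets, $x_0-\tilde x$ has at most $4\gamma k+8\gamma Ns\le k'$ non-zero entries. Therefore
$$\sigma_{k'}(x_0-\tilde x)\le4\eta/u.$$
Subtract the contribution of $\tilde x$ from the appended measurements and apply part a) of Theorem \ref{thm:free} to $x_0-\tilde x$. Since $\log(1/u)=O_\gamma(\log(2n/k))$, the stated bound follows. The three failure probabilities, including that of Theorem \ref{thm:free}, are exponentially small in $k$.
\end{proof}

\end{document}
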